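\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\renewcommand{\thesection}{\Roman{section}}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Co}{Corollary}[section]
\newtheorem{Lm}{Lemma}[section]
\newtheorem{Dfi}{Definition}[section]

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\vP}{\vec{\Phi}}
\newcommand{\vS}{\vec{\Psi}}
\newcommand{\II}{\vec{\mathbb I}}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\p}{\partial}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\pr}{pr}
\newcommand{\pf}[1]{\noindent{\bf Proof of #1.}}
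\newcommand{\fin}{\hfill$\Box$\par\medskip}

\begin{document}
\title{The Palais--Smale Property of the Area and the Sharp Form of the Viscosity Method.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:} {\it We consider immersions of a closed oriented surface into a closed manifold, with bounded area and with first variation tending to zero on Lipschitz deformations. We prove that a subsequence converges to a smooth branched minimal immersion, strongly in $W^{1,2}$ up to bubbling. It follows that the logarithmic entropy condition in Rivi\`ere's viscosity method is not needed. Critical points of the relaxed area converge, with multiplicity one and with lower semicontinuous Morse index, as soon as the penalization term tends to zero. This condition is also necessary for the convergence of the energy. In higher dimension, and with no control on the topology, the limit is a stationary integral varifold.}

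\medskip
\noindent{\bf Math. Class. 49Q05, 53A10, 49Q15, 58E12, 58E20}

\section{Introduction}

Min-max arguments naturally produce almost critical points of a Lagrangian. For the area these have little apparent compactness, and the existing constructions of minimal surfaces begin by looking for better sequences. Sacks and Uhlenbeck \cite{SU} perturb the Dirichlet energy. Colding and Minicozzi \cite{CM}, and Zhou \cite{Zh} in higher genus, improve the sweep-outs by harmonic replacement. The Almgren--Pitts theory \cite{Pit} selects almost minimizing varifolds.

The viscosity method of Rivi\`ere \cite{Ri1} penalizes the curvature. Let $N^n\subset\R^m$ be a closed sub-manifold, $\Sigma$ a closed connected oriented surface, and $p>1$. On the space ${\mathcal E}_{\Sigma,p}$ of $W^{2,2p}$ immersions of $\Sigma$ into $N^n$ one considers
\[
A^\sigma_p(\vP):=\Area(\vP)+\sigma^2F_p(\vP),\qquad F_p(\vP):=\int_\Sigma\big[1+|\II_{\vP}|^2\big]^p\,dvol_{g_{\vP}},
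\]
where $g_{\vP}$ is the induced metric and $\II_{\vP}$ is the second fundamental form in $N^n$. The main theorem of \cite{Ri1} concerns critical points $\vP_k$ of $A_p^{\sigma_k}$, $\sigma_k\to0$, with bounded area and satisfying the {\it entropy condition}
\be\label{entropy}
\sigma_k^2\,F_p(\vP_k)=o\big(1/\log\sigma_k^{-1}\big).
\ee
It says that a subsequence converges to a parametrized stationary varifold with integer multiplicity. Pigati and Rivi\`ere proved that such a limit is smooth \cite{PR1} and, for $p=2$, that its multiplicity is one \cite{PR2}. Rivi\`ere proved the lower semicontinuity of the index \cite{Ri2}. The method was simplified and extended to free boundaries by Pigati \cite{Pi}, and to constant mean curvature by Gaia and Li \cite{GL}. All these convergence theorems assume (\ref{entropy}) or its analogue. The logarithm compensates for the errors that the monotonicity formula accumulates between the viscous scale and the scale $1$.

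Our aim is to find the exact hypothesis under which these conclusions hold. The convergence we obtain is the following one. Throughout, immersions are of class $C^{1,\alpha}$ for some $\alpha>0$, so that isothermal coordinates exist.

\begin{Dfi}\label{df-conv}
A {\bf closed minimal surface} is a pair $(S,\vS)$, where $S$ is a closed Riemann surface, possibly disconnected or empty, and $\vS:S\to N^n$ is smooth, conformal, harmonic and non-constant on each component.

Immersions $\vP_k$ of $\Sigma$ {\bf bubble converge} to $(S,\vS)$ if $\Area(\vP_k)\to\Area(\vS)$ and if there are a finite set $Z\subset S$, open sets $\Omega_k$ exhausting $S\setminus Z$ and orientation preserving embeddings $\psi_k:\Omega_k\to\Sigma$ such that
\begin{itemize}
\item the conformal structures of $\psi_k^*g_{\vP_k}$ converge locally smoothly to that of $S$,
\item $\vP_k\circ\psi_k\to\vS$ strongly in $W^{1,2}_{loc}(S\setminus Z)$.
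\end{itemize}
\end{Dfi}

In this situation $S$, with small discs removed, embeds in $\Sigma$. Hence the sum of the genera of its components is at most the genus of $\Sigma$. By dominated convergence, the oriented varifolds of $\vP_k$ converge to that of $\vS$, with multiplicity one on $S$.

We write $\Ind^\sigma(\vP)$ for the Morse index of a critical point of $A_p^\sigma$. We write $\Ind(\vS)$ for the Morse index of the area with respect to variations supported away from the branch points. Our first main result is the following.

\begin{Th}\label{th-visc}
Let $p>1$ and $\sigma_k\to0$. Let $\vP_k\in{\mathcal E}_{\Sigma,p}$ be critical points of $A_p^{\sigma_k}$ with bounded area and with
\be\label{sharp}
\sigma_k^2\,F_p(\vP_k)\longrightarrow0 .
\ee
Then a subsequence bubble converges to a closed minimal surface $(S,\vS)$, and along it
\[
\lim_{k\to\infty}A_p^{\sigma_k}(\vP_k)=\Area(\vS),\qquad \Ind(\vS)\le\liminf_{k\to\infty}\Ind^{\sigma_k}(\vP_k).
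\]
\end{Th}

Condition (\ref{sharp}) cannot be weakened. Indeed, if the varifolds converge and $A_p^{\sigma_k}(\vP_k)$ tends to the mass of the limit, as in the conclusion of \cite{Ri1}, then (\ref{sharp}) holds. Some hypothesis was already known to be needed, by an example of Michelat and Rivi\`ere \cite{MR}, quoted in \cite[Proposition I.1]{Ri1}. The next proposition shows that (\ref{sharp}) is strictly weaker than (\ref{entropy}), and that it does not follow from bounds on the area and the index.

\begin{Prop}\label{pr-example}
Let $N^n$ be the flat torus $\R^4/{\mathbb Z}^4$, let $\Sigma=T^2$ and $p>1$. There are $c,C,\theta_0>0$ with the following property. If $j\ge1$ is an integer and $0<\theta:=j\,\sigma^{2/p}\le\theta_0$, then $A_p^\sigma$ has a local minimizer $\vP$ with
\[
1\le\Area(\vP)\le1+C\theta,\qquad c\,\theta^p\le\sigma^2F_p(\vP)\le C\theta .
\]
\end{Prop}

Thus, along local minimizers, the penalization term can tend to zero arbitrarily slowly, or not at all.

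Theorem~\ref{th-visc} comes from a property of the area itself, in which curvature plays no role. Let $\pr$ be the nearest point projection onto $N^n$. For $w:\Sigma\to\R^m$ set
\[
L_{\vP}(w):=\frac{d}{dt}\Big|_{t=0}\Area\big(\pr(\vP+tw)\big),\qquad \|w\|_{\vP}:=\|w\|_\infty+\big\||dw|_{g_{\vP}}\big\|_\infty .
\]
Let $\|D\Area(\vP)\|$ be the supremum of $L_{\vP}(w)$ over smooth $w$ with $\|w\|_{\vP}\le1$. Our second main result says that the area satisfies the Palais--Smale condition for this norm, up to bubbling and reparametrization.

\begin{Th}\label{th-PS}
For immersions $\vP_k:\Sigma\to N^n$ with bounded area, the following are equivalent.
\begin{itemize}
\item[(i)] $\|D\Area(\vP_k)\|\to0$.
\item[(ii)] Every subsequence has a further subsequence which bubble converges to a closed minimal surface.
\end{itemize}
\end{Th}

It is known from \cite{Ri1,PR1,PR2} that min-max values of the area are attained by closed minimal surfaces. Theorem~\ref{th-PS} finds these surfaces as limits of slices of {\it any} minimizing sequence of sweep-outs, with no penalization and no replacement.

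\begin{Co}\label{co-minmax}
Let ${\mathcal T}$ be a compact metric space and ${\mathcal T}_0$ a closed subset, possibly empty. Let ${\mathcal A}$ be a homotopy class relative to ${\mathcal T}_0$ of continuous maps $\gamma:{\mathcal T}\to{\mathcal E}_{\Sigma,p}$. Assume that $\beta:=\inf_{\gamma\in\mathcal A}\max_{\mathcal T}\Area(\gamma)$ is positive and larger than the areas on ${\mathcal T}_0$. If $\gamma_k\in{\mathcal A}$ and $\max\Area(\gamma_k)\to\beta$, then there are $\tau_k\in{\mathcal T}$ such that a subsequence of $\gamma_k(\tau_k)$ bubble converges to a closed minimal surface of area $\beta$.
\end{Co}

Part of the argument works in every dimension. Under the entropy condition, Pigati \cite{Pi} obtained a rectifiable limit in this setting. In the next statement, area means $d$-dimensional volume.

\begin{Th}\label{th-dim}
Let $d\ge2$, and let $\vP_k:\Sigma_k\to N^n$ be immersions of arbitrary closed connected $d$-manifolds, with bounded area. Assume either that $\|D\Area(\vP_k)\|\to0$, or that $\vP_k$ is critical for $A_p^{\sigma_k}$, with $2p>d$ and $\sigma_k\to0$, and that (\ref{sharp}) holds. Then every varifold limit of $\vP_k$ is integral and stationary in $N^n$.
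\end{Th}

The proofs are organized as follows. In section~\ref{s-slope} we introduce a class of test functions which are Lipschitz, but may differ on distinct sheets of the immersion. Both (\ref{sharp}) and condition (i) make the first variation uniformly small on this class.

In section~\ref{s-var} we obtain lower and upper density bounds without applying the monotonicity formula to $\vP_k$. This is what removes the logarithm. The lower bound is a Michael--Simon inequality, proved by projecting onto planes. This strategy goes back to Almgren and was developed by De Philippis and Pigati \cite{DP}. Closely related estimates appear in \cite{GR,FT,DGPR}. We need a version that tolerates an error in the dual of $C^1$, and we prove it directly. The upper bound uses Allard's strong constancy lemma \cite{Al2}, a form of which gives the integrality in \cite{Ri1}.

Section~\ref{s-conf} contains the main new step. Outside a set of small area, the {\it conformal coordinates themselves} agree with admissible test functions. We show this by a Lipschitz truncation in the manner of Acerbi and Fusco \cite{AF}. The harmonic map equation and the strong convergence follow at once, so that the regularity theory of \cite{PR1} and the induction on scales of \cite{PR2} are not used. Section~\ref{s-end} concludes by the usual bubbling analysis.

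\section{The slope of the area and the viscous relaxation.}\label{s-slope}

In this section and the next, the domain has dimension $d\ge2$, except in subsection~\ref{ss-co}.

\subsection{The slope of an immersion.}

Let $\II_N$ be the second fundamental form of $N^n\subset\R^m$. Fix $h\ge1$ with $|\II_N(e,e)|\le h|e|^2$. Writing $\II_N(d\vP,d\vP)$ for the trace with respect to $g_{\vP}$, we have
\be\label{first}
L_{\vP}(w)=\int_\Sigma\Big[\langle d\vP,dw\rangle_{g_{\vP}}+\II_N(d\vP,d\vP)\cdot w\Big]\,dvol_{g_{\vP}} .
\ee
This formula makes sense for Lipschitz $w$. By mollification, the supremum defining $\|D\Area(\vP)\|$ may be taken over Lipschitz maps. We shall use the distance
\[
\dist_{\vP}(x,x'):=\inf\big\{\diam\vP(\gamma)\ ;\ \gamma\mbox{ is a path in $\Sigma$ from $x$ to $x'$}\big\}.
\]
It is classical, and is used for instance in \cite{PS}. It lies between $|\vP(x)-\vP(x')|$ and the Riemannian distance of $g_{\vP}$. Let $[w]_{\vP}$ be the Lipschitz constant of $w$ with respect to $\dist_{\vP}$.

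\begin{Dfi}
The {\bf slope} of $\vP$ is $s(\vP):=\sup\{L_{\vP}(w)\ ;\ \|w\|_\infty\le1,\ [w]_{\vP}\le1\}$.
\end{Dfi}

Since $|dw|_{g_{\vP}}\le\sqrt d\,[w]_{\vP}$ almost everywhere,
\be\label{weaker}
s(\vP)\le C\,\|D\Area(\vP)\| .
\ee

\subsection{The slope of the critical points of $A^\sigma_p$.}

Let $\vP$ be a $W^{2,2p}$ immersion with $2p>d$. Put $f:=1+|\II_{\vP}|^2$ and let $0<\ell\le1$. Suppose that, near each point of $\Sigma$, we have $w=X\circ\vP$ for some smooth $X$ with
\be\label{ambient}
|X|+|DX|+\ell\,|D^2X|\le C_0 .
\ee
Then $\vP_t:=\pr(\vP+tw)$ is locally equal to $\Xi_t\circ\vP$, where $\Xi_t:=\pr(\mathrm{id}+tX)$. Its second fundamental form is the projection, onto its normal space in $N^n$, of
\[
D\Xi_t(\nabla d\vP)+D^2\Xi_t(d\vP,d\vP).
\]
Here $|\nabla d\vP|\le Cf^{1/2}$. At $t=0$, the $t$-derivatives of $D\Xi_t$, of the projection and of the metric are bounded, and that of $D^2\Xi_t$ is bounded by $C/\ell$. Therefore
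\be\label{dF}
\Big|\frac{d}{dt}\Big|_{t=0}F_p(\vP_t)\Big|\le C\int_\Sigma\big[f^p+\ell^{-1}f^{p-1/2}\big]\,dvol_{g_{\vP}} .
\ee
When $\ell=1$ and $X$ is bounded in $C^3$, the same formula gives
\be\label{d2F}
\Big|\frac{d^2}{dt^2}\Big|_{t=0}F_p(\vP_t)\Big|\le C\,F_p(\vP).
\ee

\begin{Lm}\label{lm-slope}{\bf[Slope of a Viscous Critical Point]}
Let $2p>d$ and $0<\sigma\le1$. Every critical point $\vP$ of $A^\sigma_p$ satisfies
\[
s(\vP)\le C\Big[\sigma^2F_p(\vP)+\big(\sigma^2F_p(\vP)\big)^{\frac1{2p}}\Area(\vP)^{1-\frac1{2p}}\Big],
\]
where $C$ depends only on $N^n\subset\R^m$, $d$ and $p$.
\end{Lm}

\pf{lemma~\ref{lm-slope}}
Let $\|w\|_\infty\le1$ and $[w]_{\vP}\le1$. We smooth $w$ at the scale $\ell:=\sigma^{1/p}$, which is also the scale of the smoothing in \cite{Ri1}, but we do so sheet by sheet.

Take a partition of unity $(\chi_i)$ of $\R^m$ subordinate to open balls $B_i$ of radius $\ell$ with bounded overlap, such that $|D^j\chi_i|\le C\ell^{-j}$ for $j\le2$. For each component $U$ of $\vP^{-1}(B_i)$, let $w_U$ be one of the values of $w$ on $U$. Since $U$ is path connected, $|w-w_U|\le2\ell$ on $U$. Define
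\[
\tilde w:=\sum_i\sum_U\chi_i(\vP)\,{\mathbf 1}_U\,w_U .
\]
Then $|w-\tilde w|\le2\ell$. Near a point $x_0$ we have $\tilde w=X\circ\vP$ with
\[
X=w(x_0)+\sum_{i\,:\,\vP(x_0)\in B_i}\chi_i\,\big(w_{U_i}-w(x_0)\big),
\]
where $U_i$ is the component containing $x_0$. This $X$ satisfies (\ref{ambient}). As $\vP$ is critical, $|L_{\vP}(\tilde w)|$ is at most $\sigma^2$ times the right-hand side of (\ref{dF}). An integration by parts in (\ref{first}) gives
\[
|L_{\vP}(w-\tilde w)|=\Big|\int_\Sigma\tr\II_{\vP}\cdot(w-\tilde w)\,dvol_{g_{\vP}}\Big|\le C\ell\int_\Sigma f^{1/2}\,dvol_{g_{\vP}} .
\]
Set $b:=\ell f^{1/2}$. Since $\sigma^2=\ell^{2p}$, we obtain
\[
|L_{\vP}(w)|\le C\int_\Sigma\big[b+b^{2p-1}+b^{2p}\big]\,dvol_{g_{\vP}}\le C\int_\Sigma\big[b+b^{2p}\big]\,dvol_{g_{\vP}} .
\]
The integral of $b^{2p}$ is $\sigma^2F_p(\vP)$, and H\"older's inequality concludes.\fin

\subsection{Proof of corollary~\ref{co-minmax}.}\label{ss-co}

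By theorem~\ref{th-PS} it suffices to find, along a subsequence, slices with $\Area\to\beta$ and $\|D\Area\|\to0$. Suppose that there are none. Then there is $\ep>0$ such that, for large $k$, the compact set ${\mathcal T}_k:=\{\Area(\gamma_k)\ge\beta-\ep\}$ is disjoint from ${\mathcal T}_0$ and $\|D\Area(\gamma_k)\|>\ep$ on it.

A partition of unity on ${\mathcal T}$ gives a continuous family of smooth maps $w_\tau$, vanishing for $\tau\in{\mathcal T}_0$, such that $\|w_\tau\|_{\gamma_k(\tau)}\le1$ and $L_{\gamma_k(\tau)}(w_\tau)\le-\ep\,{\mathbf 1}_{{\mathcal T}_k}(\tau)$.

If $\|w\|_{\vP}\le1$ and $0\le t\le t_0(N^n)$, then $\pr(\vP+tw)$ is an immersion, and its area is at most $\Area(\vP)+tL_{\vP}(w)+Ct^2\Area(\vP)$. Hence the family $\pr(\gamma_k(\tau)+tw_\tau)$ belongs to ${\mathcal A}$, and its areas are at most
\[
\max\{\beta-\ep,\ \beta+o(1)-t\ep\}+Ct^2 .
\]
For $t$ small and fixed and for $k$ large, this is less than $\beta$, a contradiction.\fin

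\section{The passage to the limit at the level of varifolds.}\label{s-var}

In this section $\vP_k:\Sigma_k\to N^n$ are immersions of closed connected $d$-manifolds with
\be\label{standing}
\Area(\vP_k)\le\Lambda,\qquad s_k:=s(\vP_k)\to0 .
\ee
We work on open sets $\om_k\subset\Sigma_k$. We assume that there is a compact set $K\subset\R^m$, each neighborhood of which contains $\vP_k(\p\om_k)$ for large $k$. The choice $\om_k=\Sigma_k$, $K=\emptyset$ is called the {\it global case}. Let $V_k$ be the varifold of $\vP_k|_{\om_k}$ and $\mu_k$ its weight. After extraction of a subsequence, $V_k$ converges to a varifold $V$ with weight $\mu$. We identify a plane $P$ with the orthogonal projection onto it.

Let $X$ be a $C^1$ vector field supported in a fixed compact subset of $\R^m\setminus K$. For large $k$, it vanishes on $\vP_k(\p\om_k)$. A path leaving $\om_k$ meets $\p\om_k$, so $w:={\mathbf 1}_{\om_k}X(\vP_k)$ satisfies $[w]_{\vP_k}\le\|DX\|_\infty$. By (\ref{first}),
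\be\label{dV}
|\delta V_k(X)|\le C\int|X|\,d\mu_k+s_k\|X\|_{C^1},
\ee
and the first term can be omitted when $X$ is tangent to $N^n$. Thus, away from $K$, the limit $V$ is stationary in $N^n$ and has bounded mean curvature in $\R^m$. By the monotonicity formula \cite[\S40]{Si}, the function $e^{Cr}r^{-d}\mu(B_r(y))$ is nondecreasing as long as $B_r(y)$ avoids $K$. In the global case this gives
\be\label{upper}
\mu(\overline{B_r(y)})\le\Theta\,r^d\quad\mbox{for all $y$ and $r$},\qquad\Theta:=C\Lambda .
\ee
The same bound holds in general, since $\mu$ is dominated by a global limit.

\begin{Lm}\label{lm-MS}{\bf[Michael--Simon Inequality for the Limit]}
For every nonnegative $\chi\in C^\infty_c(\R^m\setminus K)$,
\[
\int\chi\,d\mu\le C\,\mu(\spt\chi)^{1/d}\int(\chi+|D\chi|)\,d\mu .
\]
\end{Lm}

\pf{lemma~\ref{lm-MS}}
Let $\pi:\R^m\to\R^d$ be a coordinate projection, and let $J_\pi(P)$ be its Jacobian on the $d$-plane $P$. The symmetric matrix $\pi P\pi^T$ has eigenvalues in $[0,1]$ and determinant $J_\pi^2$. Hence $\pi P\pi^T\ge J_\pi^2\,I$.

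Let $a_k(z)$ be the sum of $\chi J_\pi$ over the points of $\om_k$ sent to $z$ by $\pi\circ\vP_k$. By the area formula, $a_k\,dz$ is the image of $\chi J_\pi^2V_k$ under $\pi$, and $|\{a_k>0\}|\le v_k:=\mu_k(\spt\chi)$. Let $\xi$ be the vector field associated with $a_k$ by lemma~\ref{lm-compress} of the appendix. The symmetric part of $D\xi$ is nonnegative, so $X:=\chi\,\pi^T(\xi\circ\pi)$ satisfies
\[
\dv_PX=\chi\,\tr(\pi P\pi^TD\xi)+P\nabla\chi\cdot\pi^T\xi\ \ge\ \chi\,J_\pi^2\,\dv\xi-|D\chi|\,|\xi| .
\]
We have $|\xi|\le Cv_k^{1/d}$ and $|D\xi|\le C$. Therefore (\ref{dV}) gives
\[
\int\chi J_\pi^2\,dV_k=\int a_k\le5\int a_k\,\dv\xi\le Cv_k^{1/d}\int(\chi+|D\chi|)\,d\mu_k+C_{\chi,\Lambda}\,s_k .
\]
By the Cauchy--Binet formula, $\sum_\pi J_\pi^2=1$. We sum over $\pi$ and let $k\to\infty$, using $\limsup v_k\le\mu(\spt\chi)$.\fin

\begin{Lm}\label{lm-int}{\bf[Integrality and Upper Density Bound]}
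The varifold $V$ is integral in $\R^m\setminus K$. In the global case, the open sets
\[
E_k:=\big\{y\in\R^m\ ;\ \mu_k(B_r(y))>2\Theta\,r^d\mbox{ for some }r>0\big\}
\]
satisfy $\mu_k(E_k)\to0$.
\end{Lm}

\pf{lemma~\ref{lm-int}}

\noindent{\bf Step 1: Rectifiability.} For $y\notin K$ and small $r$, put $\vartheta(r):=r^{-d}\mu(B_r(y))$. Lemma~\ref{lm-MS} gives $\vartheta(r/2)\le C\vartheta(r)^{1+1/d}$. If $C\vartheta(r)^{1/d}\le2^{-m}$ for one such $r$, then by iteration $\liminf_{r\to0}r^{-m}\mu(B_r(y))=0$. By differentiation of measures, this happens only on a $\mu$-null set.

So $\mu$ has positive $d$-density almost everywhere in $\R^m\setminus K$. By Allard's rectifiability theorem (\cite{Al1}, \cite[\S42]{Si}), $V$ is rectifiable there. At $\mu$-almost every $y_0\notin K$, the dilations of $V$ thus converge to a plane $P_0$ with a constant multiplicity $\theta>0$. By (\ref{upper}), $\theta\,|B_1^d|\le\Theta$.

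\medskip
\noindent{\bf Step 2: Strong constancy.} Fix such a point $y_0$ and radii $r_j\to0$. Let $W_j$ be the image of $V_{k_j}$ under $y\mapsto(y-y_0)/r_j$. If $k_j\to\infty$ fast enough, then $W_j$ converges to $P_0$ with multiplicity $\theta$, and by (\ref{dV})
\[
|\delta W_j(X)|\le\big(Cr_j+s_{k_j}r_j^{-d}\big)\|X\|_{C^1}=o(1)\,\|X\|_{C^1}\quad\mbox{for }X\in C^1_c(B_2,\R^m).
\]
Identify $P_0$ with $\R^d$, and let $\pi$ be the projection onto it. Take $\chi\in C^\infty_c(B_2)$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$. Let $a_j(z)$ now be the sum of $\chi$ over the points of the rescaled immersion lying above $z$. Then $a_j\,dz$ is the image of $\chi J_\pi W_j$. Put $a:=\theta\chi|_{P_0}$. We claim that
\be\label{L1}
a_j\to a\quad\mbox{in }L^1(\R^d).
\ee

The varifold convergence gives $\int\chi\,(|1-J_\pi|+|\pi P\pi^T-I|)\,dW_j\to0$. Hence, uniformly for $\xi$ in the unit ball of $C^1(\overline{B^d_2},\R^d)$,
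\begin{align*}
\int a_j\dv\xi&=\int\chi\,\tr(\pi P\pi^TD\xi)\,dW_j+o(1)\\
&=-\int P\nabla\chi\cdot\pi^T\xi\,dW_j+o(1)=\int a\,\dv\xi+o(1).
\end{align*}
The last equality uses the compactness of this unit ball in $C^0$. Subtracting $\xi(0)$, we find $\ep_j\to0$ such that $|\int(a_j-a)\dv\xi|\le\ep_j\|D\xi\|_\infty$ for all $\xi\in C^1_c(\R^d,\R^d)$.

By the Hahn--Banach theorem, $\Delta(a_j-a)=\sum_{i,l}\p_i\p_l\,{\mathsf m}_j^{il}$ for measures ${\mathsf m}^{il}_j$ of mass at most $C\ep_j$. After mollification, $a_j-a$ is therefore a sum of second order Riesz transforms of these measures. The weak $(1,1)$ estimate gives $|\{|a_j-a|>t\}|\le C\ep_j/t$ for all $t>0$. So $a_j\to a$ in measure. Since $a_j\ge0$ and $\int a_j\to\int a$, Scheff\'e's lemma proves (\ref{L1}).

The mass of $W_j$ in $\{1\le|y|\le2,\ |\pi y|\le1/2\}$ tends to zero. Hence $a_j$ is integer valued on $B^d_{1/2}$ outside a set of measure $o(1)$. By (\ref{L1}), $\theta$ is an integer. This proves the first assertion.

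Moreover, (\ref{L1}) implies $\|W_j\|(O)\le\theta\,|\pi(O)|+o(1)$, uniformly over open sets $O\subset B_1$. In particular,
\be\label{content}
\|W_j\|\Big(\bigcup_iB_{\rho_i}(y_i)\Big)\le\Theta\sum_i\rho_i^d+o(1),
\ee
uniformly over countable families of balls contained in $B_1$.

\medskip
\noindent{\bf Step 3: The sets $E_k$.} By (\ref{upper}) and compactness, the supremum of the radii $r$ for which $\mu_k(B_r(y))>2\Theta r^d$ for some $y$ tends to zero as $k\to\infty$.

Suppose that, along a subsequence, the restrictions of $\mu_k$ to $E_k$ converge to a measure $\nu\ne0$. Since $\nu\le\mu$, we may choose $y_0$ in step 2 so that $\frac{d\nu}{d\mu}(y_0)>0$. Let $E_j'$ be the rescaled set $E_{k_j}$. For $k_j$ large enough, $\|W_j\|(E'_j\cap B_{1/2})\ge c>0$, and the rescaled radii above are less than $1/10$.

Vitali's lemma gives disjoint balls $B_{\rho_i}(y_i)$, with $y_i\in B_{1/2}$ and $\|W_j\|(B_{\rho_i}(y_i))>2\Theta\rho_i^d$, such that the balls $B_{5\rho_i}(y_i)\subset B_1$ cover $E'_j\cap B_{1/2}$. Applied to the disjoint balls, (\ref{content}) gives $\sum\rho_i^d=o(1)$. Applied to the enlarged balls, it then gives $c\le o(1)$, which is absurd.\fin

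\pf{theorem~\ref{th-dim}}
By (\ref{weaker}) or lemma~\ref{lm-slope}, the hypothesis (\ref{standing}) holds. We apply (\ref{dV}) and lemma~\ref{lm-int} in the global case.\fin

\begin{Lm}\label{lm-quant}{\bf[Energy Quantization]}
There is $c_0>0$, depending only on $N^n\subset\R^m$ and $d$, with the following properties.
\begin{itemize}
\item[(a)] If $y\in\spt\mu$ and $0<r\le\min\{1,\dist(y,K)\}$, then $\mu(B_r(y))\ge c_0r^d$.
\item[(b)] If $K$ is finite, then either $\mu=0$ or $\mu(\R^m)\ge c_0$.
\item[(c)] When $d=2$, every nonempty closed minimal surface has area at least $c_0$.
\end{itemize}
\end{Lm}

\pf{lemma~\ref{lm-quant}}
Assertions (a) and (c) follow from integrality and the monotonicity formula. If $K$ is finite, then $\mu(K)=0$ by (\ref{upper}). Cutting off a vector field at distance $r$ from $K$ changes its first variation by $O(r^{d-1})$. So $V$ has bounded mean curvature in all of $\R^m$, and (b) follows in the same way.\fin

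\section{The passage to the limit with controlled conformal class.}\label{s-conf}

From now on $d=2$, the domain is the fixed surface $\Sigma$, and (\ref{standing}) holds. We write $D_r$ for the disc of radius $r$ centered at the origin, and $D:=D_1$. In the first two lemmas $\psi_k:D\to(\Sigma,g_{\vP_k})$ are conformal embeddings, and $u_k:=\vP_k\circ\psi_k$.

\begin{Lm}\label{lm-trunc}{\bf[Testing with the Conformal Coordinates]}
Let $H\in C^1(\overline D\times\R^m,\R^m)$ vanish for $|x|\ge1/2$, and put $w_k(x):=H(x,u_k(x))$. Then
\be\label{harm}
\int_D\Big[\nabla u_k\cdot\nabla w_k+\II_N(\nabla u_k,\nabla u_k)\cdot w_k\Big]\,dx\longrightarrow0 .
\ee
\end{Lm}

\pf{lemma~\ref{lm-trunc}}
We identify $D$ with $\psi_k(D)$ and extend $w_k$ by zero. By conformal invariance, the integral in (\ref{harm}) is $L_{\vP_k}(w_k)$. Let $\mu_k$ and $E_k$ refer to the global case. Since $\Theta$ does not depend on the subsequence, lemma~\ref{lm-int} gives $\mu_k(E_k)\to0$. The constants below may depend on $H$ and $\Lambda$, but not on $k$ or $t$.

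\medskip
\noindent{\bf Step 1: The good set.} Let $\lambda_k$ be the image under $u_k$ of the Lebesgue measure on $D$. For $t\ge1$ consider the closed set
\[
G:=\big\{y\in\R^m\setminus E_k\ ;\ \lambda_k(B_r(y))\le t\,r^2\mbox{ for all }r>0\big\}.
\]
By Vitali's lemma, the complement of $G\cup E_k$ is covered by balls $B_{5r_i}(y_i)$, where $y_i\notin E_k$ and the balls $B_{r_i}(y_i)$ are disjoint with $\lambda_k(B_{r_i}(y_i))>t\,r_i^2$. Hence
\be\label{bad}
\mu_k(\R^m\setminus G)\le\mu_k(E_k)+50\,\Theta\sum_ir_i^2\le\mu_k(E_k)+C/t .
\ee

\noindent{\bf Step 2: A length-area estimate.} Let $y\in G$. Let $\gamma$ be a path in $\overline{D_{1/2}}$, with end points $x_1$ and $x_2$, such that $u_k(\gamma)\subset\overline{B_r(y)}$. We claim that
\be\label{length}
|x_1-x_2|\le C\sqrt t\ r .
\ee
The function $v:=\min\{1,(2-|u_k-y|/r)^+\}$ equals $1$ on $\gamma$. Every line that crosses the segment $[x_1,x_2]$ orthogonally meets $\gamma$, and cuts from $D$ a chord of length at least $1$. The integral of $v+|\nabla v|$ on this chord is therefore at least $1$. We integrate over these lines and use $|\nabla u_k|^2dx=2\,dvol_{g_{\vP_k}}$ to get
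\begin{align*}
|x_1-x_2|&\le\int_D(v+|\nabla v|)\,dx\\
&\le\lambda_k(B_{2r}(y))+r^{-1}\,\lambda_k(B_{2r}(y))^{1/2}\,\big(2\mu_k(B_{2r}(y))\big)^{1/2}\le4t\,r^2+C\sqrt t\ r .
\end{align*}
This proves (\ref{length}) when $\sqrt t\,r\le1$. Otherwise (\ref{length}) follows from $|x_1-x_2|\le1$.

\medskip
\noindent{\bf Step 3: Truncation.} Let $x,x'\in\Sigma$ with $\vP_k(x)\in G$. Let $\gamma$ be a path from $x$ to $x'$, and put $r:=\diam\vP_k(\gamma)$. We apply (\ref{length}) with $y=\vP_k(x)$.

If $\gamma\subset D_{1/2}$, then $|w_k(x)-w_k(x')|\le C(|x-x'|+r)\le C\sqrt t\,r$. If not, each end point of $\gamma$ either lies outside $D_{1/2}$, where $w_k=0$, or is joined to $\p D_{1/2}$ by a sub-path in $\overline{D_{1/2}}$. Since $H$ vanishes for $|x|=1/2$, we get $|w_k|\le C\sqrt t\,r$ at both end points. In all cases
\[
|w_k(x)-w_k(x')|\le C\sqrt t\ \dist_{\vP_k}(x,x').
\]
McShane's extension theorem, applied to each component and followed by a truncation, gives a map $\tilde w_k$ on $\Sigma$ with
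\[
\tilde w_k=w_k\ \mbox{ on }\vP_k^{-1}(G),\qquad\|\tilde w_k\|_\infty\le C,\qquad[\tilde w_k]_{\vP_k}\le C\sqrt t .
\]
The differentials of $w_k$ and $\tilde w_k$ agree almost everywhere on $\vP_k^{-1}(G)$. By conformal invariance, $dw_k$ is bounded in $L^2(\Sigma,g_{\vP_k})$. With $\eta_k:=\mu_k(\R^m\setminus G)$, formula (\ref{first}) yields
\[
|L_{\vP_k}(w_k)|\le|L_{\vP_k}(\tilde w_k)|+|L_{\vP_k}(w_k-\tilde w_k)|\le C\sqrt t\,s_k+C\sqrt{\eta_k}+C\sqrt t\,\eta_k .
\]
By (\ref{bad}), $\limsup_k|L_{\vP_k}(w_k)|\le C/\sqrt t$. We conclude by letting $t\to\infty$.\fin

\begin{Lm}\label{lm-eps}{\bf[Strong Convergence under Small Area]}
There is $\ep_0>0$, depending only on $N^n\subset\R^m$, with the following property. If $\Area(u_k)\le\ep_0$, then a subsequence of $u_k$ converges strongly in $W^{1,2}(D_{1/4})$ to a smooth conformal harmonic map.
\end{Lm}

\pf{lemma~\ref{lm-eps}}
We may assume that $u_k\to u$ weakly in $W^{1,2}(D)$ and almost everywhere. By Fubini's theorem and Fatou's lemma, there is $\rho\in(1/2,1)$ such that $\int_{\p D_\rho}|\nabla u_k|^2\le C\ep_0$ along a subsequence. We may then assume that $u_k|_{\p D_\rho}$ converges uniformly to a curve $K$ of diameter at most $C\sqrt{\ep_0}$.

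Put $\kappa:=1/(20h)$ and fix $q\in K$. Choose $\ep_0$ so small that $\diam K\le\kappa$ and $\ep_0<c_0\kappa^2$. Lemma~\ref{lm-quant}(a), applied to $\om_k=\psi_k(D_\rho)$, shows that the limit measure is supported in $B_{2\kappa}(q)$. Hence
\be\label{confine}
\int_{D_\rho\cap\{|u_k-q|\ge2\kappa\}}|\nabla u_k|^2\,dx\longrightarrow0 .
\ee
Thus $(|u_k-q|-2\kappa)^+\to0$ in $W^{1,2}_0(D_\rho)$, and $|u-q|\le2\kappa$ on $D_\rho$.

Take $T\in C^1_c(\R^m,\R^m)$ with $|T|\le3\kappa$ and $T(y)=y-q$ on $B_{2\kappa}(q)$. By (\ref{confine}), the maps $v_k:=q+T(u_k)$ satisfy $v_k-u_k\to0$ in $W^{1,2}(D_\rho)$. Let $\zeta\in C^\infty_c(D_{1/2})$ be nonnegative and equal to $1$ on $D_{1/4}$. After extraction, the limit
\[
e:=\lim_k\int\zeta\,|\nabla(u_k-u)|^2\,dx
\]
exists. Let $\bar u$ be a mollification of $u$ with $|\bar u-q|\le2\kappa$ on $D_{1/2}$. Lemma~\ref{lm-trunc} applies to $w_k:=\zeta\,(v_k-\bar u)$. We have
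\[
\lim_k\int\nabla u_k\cdot\nabla w_k\,dx=e+\int\nabla u\cdot\nabla\big(\zeta(u-\bar u)\big)\,dx .
\]
Since $|v_k-\bar u|\le5\kappa$ and $|\nabla u_k|^2\le2|\nabla(u_k-u)|^2+2|\nabla u|^2$, we also have
\[
\limsup_k\Big|\int\II_N(\nabla u_k,\nabla u_k)\cdot w_k\,dx\Big|\le10\,h\kappa\,e+2h\int\zeta\,|u-\bar u|\,|\nabla u|^2\,dx .
\]
We insert these in (\ref{harm}) and let $\bar u\to u$ in $W^{1,2}$ and almost everywhere. This gives $e\le e/2$, so $e=0$.

The strong convergence shows that $u$ is weakly conformal on $D_{1/4}$. By (\ref{harm}) with $H=H(x)$, it is weakly harmonic there. It is smooth by H\'elein's theorem \cite{He}.\fin

\begin{Lm}\label{lm-neck}{\bf[No Area in Long Cylinders]}
Let $(a_k,b_k)\times S^1$ be conformally embedded in $(\Sigma,g_{\vP_k})$, with $b_k-a_k\to\infty$. Assume that the largest area of a sub-cylinder of length one tends to zero. Then the area of the whole cylinder tends to zero.
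\end{Lm}

\pf{lemma~\ref{lm-neck}}
We argue as in \cite{Ri1}. Suppose the conclusion fails. After passing to a subsequence and shortening the cylinders, we may assume that their areas converge to a number in $(0,c_0)$. In the first and in the last sub-cylinder of length one, choose circles whose images have length $o(1)$. Along a subsequence, these images converge to two points. The region between the two circles contradicts lemma~\ref{lm-quant}(b).\fin

\section{The proofs of theorems~\ref{th-visc} and~\ref{th-PS}.}\label{s-end}

\begin{Th}\label{th-slope}
Let $\vP_k:\Sigma\to N^n$ be immersions with bounded area and $s(\vP_k)\to0$. Then a subsequence bubble converges to a closed minimal surface.
\end{Th}

\pf{theorem~\ref{th-slope}}
Given lemmas~\ref{lm-eps} and~\ref{lm-neck}, this is the classical construction of \cite{SU,Pa}. We pass to subsequences freely.

Call a sequence of open sets $\om_k\subset\Sigma$ {\it resolved} if definition~\ref{df-conv} holds with $\om_k$ in place of $\Sigma$. A finite disjoint union of resolved sequences is resolved, and sets of area $o(1)$ may be added to it. Call {\it neck} a sequence of conformally embedded cylinders $(a_k,b_k)\times S^1$ such that $b_k-a_k\to\infty$ and, for every $R$, the areas of the two end pieces of length $R$ tend to zero.

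\medskip
\noindent{\bf Step 1: One generation of bubbles.} Let $S_0$ be a closed Riemann surface and $Z_0$ a finite subset. Let $\psi_k:\Omega_k\to\Sigma$ be embeddings of an exhaustion of $S_0\setminus Z_0$, along which the conformal structures converge locally smoothly. Local isothermal coordinates can then be chosen to converge smoothly as well.

The area measures converge to a finite measure $\nu$ on $S_0\setminus Z_0$. Let $Z_1$ be the finite set of its atoms of mass at least $\ep_0$. By lemma~\ref{lm-eps}, $\vP_k\circ\psi_k$ converges strongly in $W^{1,2}_{loc}(S_0\setminus(Z_0\cup Z_1))$ to a conformal harmonic map of finite energy. This map extends smoothly to $S_0$, by the removal of singularities in \cite{SU}. We discard the components on which it is constant.

Around $z\in Z_1$ take a coordinate disc $D$ with $\nu(\overline D\setminus\{z\})<\ep_0/2$. In the isothermal coordinates of $\vP_k$, let $D_{r_k}(x_k)\subset D$ have the smallest radius among the discs of area $\ep_0/2$. Then $r_k\to0$ and $x_k\to z$, and every disc of radius $r_k$ in $D$ has area at most $\ep_0/2$. By lemma~\ref{lm-eps}, the maps $\vP_k\circ\psi_k(x_k+r_k\,\cdot)$ converge strongly in $W^{1,2}_{loc}({\mathbb C})$. The limit is non-constant, and it extends to a minimal sphere. If $R_k\to\infty$ and $\rho_k\to0$ slowly enough, then $D_{R_kr_k}(x_k)$ is resolved by this sphere, and $D_{\rho_k}(x_k)\setminus\overline{D_{R_kr_k}(x_k)}$ is a neck.

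Consequently, if the exhaustion $\Omega_k$ grows slowly enough, then $\psi_k(\Omega_k)$ is the disjoint union of a resolved sequence and of finitely many necks, up to a set of area $o(1)$. If $\nu\ne0$, the resolved part has limiting area at least $c_0$, by lemma~\ref{lm-quant}(c).

\medskip
\noindent{\bf Step 2: Every neck is resolved.} We argue by induction on the least integer $j$ such that the limiting area of the neck is less than $jc_0$. If lemma~\ref{lm-neck} applies, the neck is resolved by the empty surface.

Otherwise there are $\tau_k$ such that the area of $(\tau_k,\tau_k+1)\times S^1$ stays bounded away from zero. By the definition of a neck, $\tau_k-a_k$ and $b_k-\tau_k$ tend to infinity. We apply step 1 with $S_0\setminus Z_0=\R\times S^1$ and with $\psi_k$ the translation by $\tau_k$. Here $\nu\ne0$, so $j\ge2$. Since $\nu$ is finite, the two cylinders left over by a slowly growing exhaustion are necks. All the new necks have limiting area less than $(j-1)c_0$, and the induction applies to them.

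\medskip
\noindent{\bf Step 3: The whole surface.} Remove three points from $\Sigma$, and consider the complete hyperbolic metric conformal to $g_{\vP_k}$. The Deligne--Mumford compactness theorem \cite[Chapter IV]{Hu} gives $S_0$, $Z_0$ and $\psi_k$ as in step 1, such that the complement of $\psi_k(\Omega_k)$ consists of the collars of the pinching geodesics and of three cusps. The ends of these cylinders correspond to the points of $Z_0$.

Since $\nu$ is finite, the collars are necks if the exhaustion grows slowly. The cusps are necks too, once they are cut so far out that the remainder has area $o(1)$. By steps 1 and 2, $\Sigma$ is resolved.\fin

\pf{theorem~\ref{th-PS}}
The implication from (i) to (ii) follows from (\ref{weaker}) and theorem~\ref{th-slope}.

For the converse, suppose that $\vP_k$ bubble converges to $(S,\vS)$, and let $\|w_k\|_{\vP_k}\le1$. It suffices to show that $L_{\vP_k}(w_k)\to0$ along a subsequence. The Dirichlet integrals of the maps $w_k$ are bounded by the areas. So we may assume that $w_k\circ\psi_k\to w$ weakly in $W^{1,2}_{loc}(S\setminus Z)$ and almost everywhere, where $w\in W^{1,2}\cap L^\infty(S)$.

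For a compact set $Q\subset S\setminus Z$, the contribution of $\psi_k(Q)$ to (\ref{first}) converges to
\[
\int_Q\big[\langle d\vS,dw\rangle+\II_N(d\vS,d\vS)\cdot w\big].
\]
The remaining contribution is at most $C\Area(\vS|_{S\setminus Q})+o(1)$ in absolute value. As $Q$ increases to $S\setminus Z$, both quantities tend to zero, the first one because $\vS$ is harmonic.\fin

\pf{theorem~\ref{th-visc}}
By lemma~\ref{lm-slope} and (\ref{sharp}), $s(\vP_k)\to0$. Theorem~\ref{th-slope} gives the bubble convergence, and (\ref{sharp}) gives the convergence of the energy. For the index we follow the idea of \cite{Ri2}.

Let $w^1,\dots,w^I$ be a basis of a space of smooth sections of $\vS^*TN^n$, supported away from the branch points, on which the second variation of the area is negative definite. This quadratic form is continuous in $W^{1,2}$. Using logarithmic cut-offs, we may therefore assume that the supports also avoid $Z$. Near these supports $\vS$ is locally an embedding, so a partition of unity gives
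\[
w^i=\sum_l{\mathbf 1}_{U_l}\,X^i_l(\vS).
\]
Here the $U_l$ are finitely many coordinate discs compactly contained in $S\setminus Z$, and $X^i_l\in C_c^\infty(\R^m,\R^m)$ vanishes near $\vS(\p U_l)$.

Take any subsequence. After a further extraction and a small change of the radii, $\vP_k\circ\psi_k\to\vS$ uniformly on each $\p U_l$, and almost everywhere on $U_l$ together with the first derivatives. For large $k$, the maps
\[
w_k^i:=\sum_l{\mathbf 1}_{\psi_k(U_l)}\,X^i_l(\vP_k)
\]
are then locally of the form $X\circ\vP_k$, with $X$ bounded in $C^3$. Put $\vP_{k,t}:=\pr(\vP_k+\sum_it_iw^i_k)$ for small $t\in\R^I$.

The Hessian at $t=0$ of $\Area(\vP_{k,t})$ converges to that of $\Area(\pr(\vS+\sum_it_iw^i))$. Indeed, the integrands converge almost everywhere, and they are dominated by $C|d(\vP_k\circ\psi_k)|^2$, which converges in $L^1$. The limit is negative definite. By (\ref{d2F}) and (\ref{sharp}), the Hessian of $\sigma_k^2F_p(\vP_{k,t})$ tends to zero. Since $\vP_k$ is critical, we conclude that $\Ind^{\sigma_k}(\vP_k)\ge I$ for large $k$.\fin

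\appendix
\section{Appendix}

The first lemma compresses a set of small measure by a $1$-Lipschitz map close to the identity. Maps of this kind were studied in the plane by Alberti, Cs\"ornyei and Preiss \cite{ACP}. Optimal transport enters as it does in Serre's determinant inequality \cite{Se}. What matters here is the pointwise bound on $D\xi$, which the transport map itself does not satisfy.

\begin{Lm}\label{lm-compress}
Let $a\in L^1(\R^d)$ be nonnegative, with $|\{a>0\}|\le v<\infty$. There is a smooth vector field $\xi$ on $\R^d$ such that
\[
|\xi|\le C_d\,v^{1/d},\qquad|D\xi|\le C_d,\qquad D\xi+D\xi^T\ge0,\qquad\int a\,\dv\xi\ge\frac15\int a .
\]
\end{Lm}

\pf{lemma~\ref{lm-compress}}
We may assume that $a\ne0$. Choose a compact set $Q\subset\{a>0\}$ with $\alpha:=\int_Qa\ge\frac12\int a$, and define $R$ by $|B_R|=2v$. Among the $1$-Lipschitz maps $Y:\R^d\to\R^d$, we minimize
\[
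{\mathcal F}(Y):=\int_Qa\,|\det DY|+\frac{\alpha}{2R}\,\|Y-\mathrm{id}\|_\infty .
\]
A minimizer $Y$ exists, by the Arzel\`a--Ascoli theorem and the weak$^*$ continuity of Jacobians. Since ${\mathcal F}(Y)\le{\mathcal F}(\mathrm{id})=\alpha$, we have $\|Y-\mathrm{id}\|_\infty\le2R$.

The compact set $Y(Q)$ has measure at most $v$. It therefore lies in a bounded open set $O$ with $|O|\le2v$. We transport $O$ onto the ball centered at the origin which has the same measure. By the theorems of Brenier and McCann \cite[Theorems 2.12 and 4.8]{Vi}, there is an $R$-Lipschitz convex function $\phi_0$ on $\R^d$ whose Alexandrov Hessian has determinant $1$ almost everywhere in $O$. Hence $\Delta\phi_0\ge d$ in $O$ in the sense of distributions. A mollification $\phi$ of $\phi_0$ is convex, has bounded Hessian, and satisfies $|\nabla\phi|\le R$ everywhere and $\Delta\phi\ge d$ on $Y(Q)$.

For small $t>0$, the map $\mathrm{id}-t\nabla\phi$ is $1$-Lipschitz. On $Y(Q)$ its Jacobian is at most $(1-t\Delta\phi/d)^d\le1-t$. Comparing $Y$ with $(\mathrm{id}-t\nabla\phi)\circ Y$, we get
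\[
0\le-t\int_Qa\,|\det DY|+\frac{t\alpha}{2},\qquad\mbox{that is,}\qquad\int_Qa\,|\det DY|\le\frac\alpha2 .
\]

Put $\xi_0:=\mathrm{id}-Y$. Since $Y$ is $1$-Lipschitz, $D\xi_0$ is bounded and its symmetric part is nonnegative. If $\lambda_i\in[0,1]$ are the singular values of $DY$, then
\[
\dv\xi_0\ge\sum_i(1-\lambda_i)\ge1-\prod_i\lambda_i=1-|\det DY| .
\]
Thus $\int a\,\dv\xi_0\ge\alpha/2\ge\frac14\int a$. A sufficiently fine mollification of $\xi_0$ has all the required properties.\fin

\pf{proposition~\ref{pr-example}}
Let ${\mathcal C}_j\subset{\mathcal E}_{\Sigma,p}$ be the set of immersions such that $|\int_\Sigma\vP^*(dy_1\wedge dy_2)|=1$ and whose normal bundle has Euler number $\pm2j$. This set is open and closed in the $C^1$ topology, and it is invariant under reparametrization. Its elements have area at least $1$.

Fix a Whitney kink, that is, a smooth immersion of $\R^2$ into $\R^4$ which is the standard embedding outside the unit disc and has exactly one double point, which is transverse. Put $\ell:=\sigma^{1/p}$. If $\theta=j\ell^2$ is small, the coordinate torus contains $j$ disjoint discs of radius $\ell$. Replace each of them by the kink dilated by $\ell$. The result lies in ${\mathcal C}_j$, and its energy is at most $1+\sigma^2+Cj\ell^2\le1+C\theta$.

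By the compactness theorem of Langer and Breuning \cite{La,Br}, a sequence with bounded $A^\sigma_p$ subconverges, after reparametrization, in $C^1$ and weakly in $W^{2,2p}$. So $A_p^\sigma$ attains its minimum on ${\mathcal C}_j$, at a local minimizer $\vP$. This gives the bounds on the area and the upper bound on $\sigma^2F_p(\vP)$.

Finally, the Euler number is, up to a constant factor, the integral of the normal curvature. By the Ricci equation and H\"older's inequality,
\[
\theta=j\ell^2\le C\ell^2\int_\Sigma|\II_{\vP}|^2\,dvol_{g_{\vP}}\le C\big(\sigma^2F_p(\vP)\big)^{1/p}\Area(\vP)^{1-1/p}.
\]
This is the lower bound.\fin

\begin{thebibliography}{DGPR}
\bibitem[AF]{AF} E. Acerbi, N. Fusco, {\it Semicontinuity problems in the calculus of variations}, Arch. Rational Mech. Anal. 86 (1984).
\bibitem[ACP]{ACP} G. Alberti, M. Cs\"ornyei, D. Preiss, {\it Structure of null sets in the plane and applications}, European Congress of Mathematics, EMS, 2005.
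\bibitem[Al1]{Al1} W. K. Allard, {\it On the first variation of a varifold}, Ann. of Math. 95 (1972).
\bibitem[Al2]{Al2} W. K. Allard, {\it An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled}, Proc. Sympos. Pure Math. 44 (1986).
\bibitem[Br]{Br} P. Breuning, {\it Immersions with bounded second fundamental form}, J. Geom. Anal. 25 (2015).
\bibitem[CM]{CM} T. H. Colding, W. P. Minicozzi II, {\it Width and finite extinction time of Ricci flow}, Geom. Topol. 12 (2008).
\bibitem[DGPR]{DGPR} G. De Philippis, L. Gennaioli, A. Pigati, F. Rindler, {\it Scale-invariant bounds on thin sets for measures satisfying a first-order PDE and the anisotropic Michael--Simon inequality}, arXiv:2609.34573.
\bibitem[DP]{DP} G. De Philippis, A. Pigati, {\it Michael--Simon inequality for anisotropic energies close to the area via multilinear Kakeya-type bounds}, arXiv:2601.10647.
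\bibitem[FT]{FT} B. Firester, R. Tsiamis, {\it The anisotropic Michael--Simon inequality}, arXiv:2608.31164.
\bibitem[GL]{GL} F. Gaia, X. Li, {\it Existence of constant mean curvature surfaces with controlled topology in 3-manifolds}, arXiv:2602.16635.
\bibitem[GR]{GR} L. Gennaioli, F. Rindler, {\it Concentration phenomena and the Vanishing Mass Conjecture}, arXiv:2608.20899.
\bibitem[He]{He} F. H\'elein, {\it Harmonic maps, conservation laws and moving frames}, Cambridge University Press, 2002.
\bibitem[Hu]{Hu} C. Hummel, {\it Gromov's compactness theorem for pseudo-holomorphic curves}, Birkh\"auser, 1997.
\bibitem[La]{La} J. Langer, {\it A compactness theorem for surfaces with $L_p$-bounded second fundamental form}, Math. Ann. 270 (1985).
\bibitem[MR]{MR} A. Michelat, T. Rivi\`ere, {\it A viscosity method for the min-max construction of closed geodesics}, ESAIM Control Optim. Calc. Var. 22 (2016).
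\bibitem[Pa]{Pa} T. H. Parker, {\it Bubble tree convergence for harmonic maps}, J. Differential Geom. 44 (1996).
\bibitem[PS]{PS} A. Petrunin, S. Stadler, {\it Metric-minimizing surfaces revisited}, Geom. Topol. 23 (2019).
\bibitem[Pi]{Pi} A. Pigati, {\it The viscosity method for min-max free boundary minimal surfaces}, Arch. Ration. Mech. Anal. 244 (2022); arXiv:2007.06004.
\bibitem[PR1]{PR1} A. Pigati, T. Rivi\`ere, {\it The regularity of parametrized integer stationary varifolds in two dimensions}, Comm. Pure Appl. Math. 73 (2020); arXiv:1708.02211.
\bibitem[PR2]{PR2} A. Pigati, T. Rivi\`ere, {\it A proof of the multiplicity one conjecture for min-max minimal surfaces in arbitrary codimension}, Duke Math. J. 169 (2020); arXiv:1807.04205.
\bibitem[Pit]{Pit} J. T. Pitts, {\it Existence and regularity of minimal surfaces on Riemannian manifolds}, Princeton University Press, 1981.
\bibitem[Ri1]{Ri1} T. Rivi\`ere, {\it A viscosity method in the min-max theory of minimal surfaces}, Publ. Math. IH\'ES 126 (2017), 177--246; arXiv:1508.07141.
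\bibitem[Ri2]{Ri2} T. Rivi\`ere, {\it Lower semi-continuity of the index in the viscosity method for minimal surfaces}, Int. Math. Res. Not. (2021); arXiv:1808.00426.
\bibitem[SU]{SU} J. Sacks, K. Uhlenbeck, {\it The existence of minimal immersions of 2-spheres}, Ann. of Math. 113 (1981).
\bibitem[Se]{Se} D. Serre, {\it Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018).
\bibitem[Si]{Si} L. Simon, {\it Lectures on geometric measure theory}, Australian National University, 1983.
\bibitem[Vi]{Vi} C. Villani, {\it Topics in optimal transportation}, American Mathematical Society, 2003.
\bibitem[Zh]{Zh} X. Zhou, {\it On the existence of min-max minimal surface of genus $g\ge2$}, Commun. Contemp. Math. 19 (2017).
\end{thebibliography}

\end{document}
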